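\documentclass[11pt]{article}

\usepackage{amssymb,amsmath}
\usepackage{cite}
\usepackage{hyperref}
\usepackage[top=0.8in, bottom=0.9in, left=0.9in, right=0.9in]{geometry}

\def\calC{\mathcal{C}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newenvironment{proof}{\noindent {\textbf{Proof:}}\rm}{\hfill $\Box$ \rm\bigskip}

\title{Constructing a Single Face in Arrangements of Segments and Arcs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\vspace{-0.5in}
\begin{abstract}
We give a faster deterministic algorithm for the single face problem. The input is a set $S$ of $n$ segments or $x$-monotone arcs in the plane and a point $p$, and the output is the face of the arrangement of $S$ that contains $p$.

For segments, the algorithm takes $O(n\log n)$ time, which is optimal. The best earlier deterministic bound was $O(n\alpha^2(n)\log n)$ [Amato, Goodrich, and Ramos, 1995], where $\alpha(n)$ is the inverse Ackermann function. Even a deterministic bound of $O(n\alpha(n)\log n)$ was an open problem.

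For arcs of which any two intersect at most $s$ times, the algorithm takes $O(\lambda_{s+1}(n)\log n)$ time, where $\lambda_s(n)$ is the maximum length of a Davenport--Schinzel sequence of order $s$ on $n$ symbols. This saves at least a logarithmic factor over the deterministic $O(\lambda_{s+2}(n)\log^2 n)$ bound [Guibas, Sharir, and Sifrony, 1989]. It also improves the randomized $O(\lambda_{s+2}(n)\log n)$ bound [Chazelle, Edelsbrunner, Guibas, Sharir, and Snoeyink, 1993], and it equals the best bound known for the lower envelope of the arcs [Hershberger, 1989].
\end{abstract}

\section{Introduction}
\label{sec:intro}

Let $S$ be a set of $n$ arcs in the plane and let $p$ be a point on none of them. The {\em single face problem} asks for the face of the arrangement of $S$ that contains $p$. The arrangement may have quadratic size, but one face always has nearly linear size, so the aim is to find the face without building the rest. The problem is the main step in motion planning with two degrees of freedom~\cite{GSS}, and it is a subroutine in algorithms for zones~\cite{EGPPSS} and for many faces~\cite{Wang22}. In this paper, we show that a single face can be computed deterministically within the time known for a lower envelope.

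\paragraph{The segment case.}
A face in an arrangement of $n$ segments has $O(n\alpha(n))$ edges, where $\alpha(n)$ is the inverse Ackermann function, and this is tight (see~\cite{SA}). Edelsbrunner, Guibas, and Sharir~\cite{EGS} computed the face in $O(n\alpha(n)\log^2 n)$ time, and Mitchell~\cite{Mitchell} did so in $O(n\log^2 n)$ time. Chazelle, Edelsbrunner, Guibas, Sharir, and Snoeyink~\cite{CEGSS} gave a randomized algorithm with $O(n\alpha(n)\log n)$ expected time. The fastest deterministic algorithm, due to Amato, Goodrich, and Ramos~\cite{AGR}, takes $O(n\alpha^2(n)\log n)$ time. In his recent paper on many faces in line arrangements, Wang~\cite{Wang26} records as an open problem whether $O(n\alpha(n)\log n)$ time can be achieved deterministically. The lower bound in the algebraic decision tree model is $\Omega(n\log n)$, because the lower envelope of lines is a special case.

We obtain a deterministic algorithm with $O(n\log n)$ running time. This answers the question and closes the gap to the lower bound.

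\paragraph{The arc case.}
Suppose that any two arcs intersect at most $s$ times, for a constant $s$. Let $\lambda_s(n)$ be the maximum length of a Davenport--Schinzel sequence of order $s$ on $n$ symbols. Guibas, Sharir, and Sifrony~\cite{GSS} proved that a face has $O(\lambda_{s+2}(n))$ edges and computed it in $O(\lambda_{s+2}(n)\log^2 n)$ time. We know of no later deterministic improvement for general arcs. The randomized algorithm of~\cite{CEGSS} takes $O(\lambda_{s+2}(n)\log n)$ expected time. For the lower envelope, Hershberger~\cite{Hershberger} achieved the smaller bound $O(\lambda_{s+1}(n)\log n)$.

Our algorithm computes the face deterministically in $O(\lambda_{s+1}(n)\log n)$ time for every $s\geq 1$. The result for segments is the case $s=1$. For $s=2$, which includes circular and parabolic arcs, the time is $O(n\alpha(n)\log n)$. The earlier bounds in this case were $O(n2^{\alpha(n)}\log^2 n)$ (deterministic) and $O(n2^{\alpha(n)}\log n)$ (randomized).

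\paragraph{Our approach.}
Two of our steps resemble an idea in Wang's algorithm for many faces~\cite[Lemma~4]{Wang22}. He merges convex hulls quickly by arranging for them to be pairwise disjoint. Each hull can then be replaced by one representative segment, and a sweep over the representatives tells how the real hulls must be combined. We use representatives twice. In Section~\ref{sec:outer}, each connected cluster of arcs is replaced by one representative, and a sweep over the representatives yields an order in which the arcs can be combined by linear-time merges. In Section~\ref{sec:merge}, each run of disjoint subarcs is replaced by one representative, and the slow algorithm of~\cite{GSS} is applied to the representatives only.

Our arcs are not disjoint, so the first half of the algorithm creates the disjointness. It covers the boundary of the face by $O(\lambda_{s+1}(n))$ subarcs that form $O(\log^4 n)$ crossing-free sets. The second half computes a face in the overlay of such sets at a cost of $O(\log n)$ per subarc.

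Several earlier ideas are involved. The interval tree in Section~\ref{sec:general} is Hershberger's~\cite{Hershberger}. For segments, the problem of Section~\ref{sec:outer} is projectively equivalent to computing a cell in an arrangement of rays, which Alevizos, Boissonnat, and Preparata~\cite{ABP} solved optimally. Two of our counting arguments follow Clarkson and Shor~\cite{CS} and Har-Peled~\cite{HarPeled}. The closest precedent for Section~\ref{sec:merge} is Chan's algorithm for triangulating polygons with holes~\cite{Chan}, which builds on~\cite{EppsteinGS}. He also unites nets for vertical segments taken from a few crossing-free sets, and then applies planar separators to the trapezoidal decomposition of the union. His running time grows with the number of crossings between the sets. That number can be quadratic here, and we avoid paying for it by keeping only one face at every step.

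\paragraph{Outline.}
Section~\ref{sec:pre} fixes the notation and states the known results that we use. Section~\ref{sec:cover} constructs the crossing-free sets, and Section~\ref{sec:merge} computes the face from them.

\section{Preliminaries}
\label{sec:pre}

An {\em arc} is the graph of a continuous function on a bounded closed interval, and we identify the arc with the function. Any two arcs of $S$ have at most $s$ common points, where $s\geq 1$ is a constant. (Curves with $O(1)$ vertical tangents are first cut into $x$-monotone pieces.) As usual, the input is taken to be in general position~\cite{SA}. That is, two arcs cross wherever they meet, no three arcs have a common point, no endpoint lies on another arc, and $p$, the endpoints, and the crossings have distinct abscissae. We work in the real RAM. It takes $O(1)$ time to evaluate an arc, to find the crossings of two arcs, and to compare two arcs immediately to the left or right of a given abscissa. Logarithms are binary, and inputs of constant size are handled by brute force.

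A {\em subarc} is a closed piece of positive length of an arc of $S$. Two subarcs {\em overlap} if they share a piece of positive length. A {\em plane set} is a set of subarcs with pairwise disjoint relative interiors. For a set $A$ of subarcs, $F_p(A)$ is the connected component of the complement of their union that contains $p$, and $|F|$ is the number of edges of a face $F$. An abscissa is {\em generic} if it differs from those of the finitely many endpoints and crossings under discussion. A point is generic if its abscissa is.

\paragraph{Envelopes.}
A Davenport--Schinzel sequence of order $s$ has no two equal adjacent symbols and no alternating subsequence $a,b,a,b,\ldots$ of length $s+2$. We use the following standard facts~\cite{SA}:
\[
\lambda_s(a)+\lambda_s(b)\leq\lambda_s(a+b),\qquad \lambda_s(2n)=O(\lambda_s(n)),\qquad \lambda_s(n)=O(n\log^* n).
\]
Also, $\lambda_2(n)=2n-1$, $\lambda_3(n)=\Theta(n\alpha(n))$, and $\lambda_4(n)=\Theta(n2^{\alpha(n)})$.

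An upper envelope is $-\infty$, and a lower envelope is $+\infty$, wherever none of its subarcs is defined. Two envelopes can be merged in linear time. If $m$ subarcs all have their left endpoints, or all have their right endpoints, on one vertical line, then their envelopes have $O(\lambda_{s+1}(m))$ edges~\cite{Hershberger}. Hence, if such subarcs are placed at the leaves of a binary tree of height $O(\log m)$, the envelopes of all nodes can be computed in $O(\lambda_{s+1}(m)\log m)$ time.

\paragraph{Known tools.}
We need three published results. All three algorithms are deterministic.

\begin{lemma}[\cite{GSS}]\label{lem:gss}
A face in an arrangement of $m$ subarcs has $O(\lambda_{s+2}(m))$ edges and can be computed in $O(\lambda_{s+2}(m)\log^2 m)$ time.
\end{lemma}

\begin{lemma}[Combination lemma and red-blue merge~\cite{EGS,GSS}]\label{lem:redblue}
Consider a red family and a blue family, each consisting of pairwise disjoint connected open regions bounded by subarcs and vertical segments. Suppose that some marked points are given, each lying in one red and one blue region. Let $M$ be the total number of edges and marked points. For each marked point, take the component of the intersection of its two regions that contains it. The distinct components obtained in this way have $O(M)$ edges in total and can be computed in $O(M\log M)$ time.
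\end{lemma}

\begin{lemma}[\cite{LT}]\label{lem:separator}
Given a planar graph with $m$ vertices and a number $r\geq 1$, we can find in $O(m\log m)$ time a set of $O(m/\sqrt r)$ vertices whose removal leaves components with at most $r$ vertices each.
\end{lemma}

The subarcs that we produce may touch or overlap, which does not affect these tools. For Lemma~\ref{lem:gss}, we unite subarcs of the same arc that meet, and we prolong infinitesimally any subarc that ends on another one. For Lemma~\ref{lem:redblue}, we separate coinciding red and blue edges by shrinking the blue regions infinitesimally.

\section{Covering the face by a few plane sets}
\label{sec:cover}

In this section, we compute $O(\log^4 n)$ plane sets of total size $O(\lambda_{s+1}(n))$ whose union contains the boundary of $F_p(S)$. Section~\ref{sec:corridor} introduces our main object and bounds its size. Sections~\ref{sec:outer} and~\ref{sec:zone} solve two special cases in which the subarcs are attached to a vertical line. Section~\ref{sec:general} reduces the general case to these.

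\subsection{Corridors}
\label{sec:corridor}

Consider a list of subarcs, no two of which overlap. Here we regard each element as defined on the interior of its $x$-range. A {\em block} is a nonempty run of consecutive elements. The {\em floor} $f_u$ of a block $u$ is the upper envelope of the elements that precede $u$. Its {\em ceiling} $g_u$ is the lower envelope of the elements that follow $u$. The {\em closing abscissa} of $u$ is
\[
c(u)=\inf\{x \mid f_u(x)>g_u(x)\},
\]
where $\inf\emptyset=\infty$. If $u\subseteq w$, then $c(u)\leq c(w)$.

We say that $u$ is {\em active} at $x$ if $x<c(u)$ and some element of $u$ is defined at $x$. The {\em corridor} of $u$ consists of $f_u$ and $g_u$, restricted to the abscissae at which $u$ is active. Its {\em size} is one plus its number of edges.

\begin{lemma}\label{lem:two}
Let the list be partitioned into blocks. At a generic abscissa $x$, each element attains the floors of at most two active blocks.
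\end{lemma}
\begin{proof}
Suppose that $a$ attains the floors of three active blocks $u_1,u_2,u_3$, in list order. Some element $b$ of $u_2$ is defined at $x$. Since $b$ precedes $u_3$, we have $b(x)<a(x)$. But $a$ precedes $u_1$ and $b$ follows $u_1$, so $c(u_1)\leq x$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:size}
If a list of $m$ subarcs is partitioned into blocks, then their corridors have total size $O(\lambda_{s+2}(m))$. The total size is $O(\lambda_{s+1}(m))$ if all right endpoints lie on one vertical line.
\end{lemma}
\begin{proof}
By symmetry, it suffices to count the edges of the floors. Write $\lambda$ for $\lambda_{s+2}$ in the first case and for $\lambda_{s+1}$ in the second. We first treat the gaps between consecutive elements, and then pass to blocks by sampling.

Let the list be $a_1,\ldots,a_m$, and let $U_i$ be the upper envelope of $a_1,\ldots,a_i$. Let $x_i$ be the infimum of the abscissae at which one of $a_1,\ldots,a_i$ is above one of $a_{i+1},\ldots,a_m$. In particular, $x_m=\infty$. A crossing $q$ of two elements is {\em exposed} if, for some $i$ with $x(q)<x_i$, the envelope $U_i$ passes from one of the two elements to the other at $q$. We claim that there are $O(\lambda(m))$ exposed crossings.

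Let $\iota(a_j,x)$ be the smallest $i\geq j$ with $x<x_i$. We write down a sequence in rounds $i=1,\ldots,m$. Round $i$ scans the generic abscissae $x$ from left to right, and writes $a$ whenever $a$ attains $U_i$ at $x$ and $\iota(a,x)=i$. Equal adjacent symbols are collapsed.

Let $q$ be an exposed crossing of $a_j$ and $a_k$, where $j<k$. After discarding at most $m$ crossings, we may assume that $x(q)$ is none of the numbers $x_i$. Then $x_j,\ldots,x_{k-1}$ are all smaller than $x(q)$. So $\iota(a_j,\cdot)$ and $\iota(a_k,\cdot)$ have the same constant value $i'$ near $x(q)$. This value is at most the index that exposes $q$, and hence $U_{i'}$ also switches between $a_j$ and $a_k$ at $q$. Thus $q$ causes a change of symbol in round $i'$, and it suffices to bound the length of the sequence.

Fix $a=a_j$ and $b=a_k$ with $j<k$, and delete all other symbols. The rounds before round $k$ can write only $a$. Suppose that round $i\geq k$ writes one of the two symbols at $x$, and a later round writes one of them at $x'$. Then $x<x_i\leq x'$ by the definition of $\iota$. So, from round $k$ on, we obtain a subsequence of the left-to-right edge sequence of the upper envelope of $a$ and $b$. That envelope changes symbol at most $s+2$ times: once at the later left endpoint, once at each crossing, and once at the earlier right endpoint.

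The copies of $a$ written before round $k$ can add one change, and only if the envelope begins with $b$. If the two $x$-ranges are disjoint, there are at most two changes altogether. Otherwise, suppose that the envelope begins with $b$ and does change at the later left endpoint. Then $a$ starts above $b$. So $x_j,\ldots,x_{k-1}$ are at most the abscissa at which $a$ starts, and no round before round $k$ writes $a$. The extra change and the change at the later left endpoint therefore do not both occur. Hence there are at most $s+2$ changes, and at most $s+1$ if the right endpoints have a common abscissa. The sequence is thus a Davenport--Schinzel sequence of order $s+2$ or $s+1$, respectively, which proves the claim.

Now consider an edge of the floor in a corridor. It begins in one of three ways:
\begin{enumerate}
\item its block becomes active;
\item its element begins, or the element of the preceding edge ends;
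\item the floor passes from one element to another at a crossing.
\end{enumerate}
There are at most $m$ edges of the first kind. By Lemma~\ref{lem:two}, each endpoint and each crossing accounts for at most two edges of the other kinds. It remains to bound the set $Q$ of crossings that occur in the third kind.

For each $q\in Q$, fix a block $u$ in whose corridor $q$ occurs. Delete every block independently with probability $1/2$. With probability at least $1/8$, the block $u$ is deleted and the two elements through $q$ survive. In that event, let $i$ be the number of surviving elements that precede $u$. In the surviving list, we have $x_i\geq c(u)>x(q)$ and $U_i\leq f_u$, so $q$ is exposed. Taking expectations and applying the claim gives $|Q|/8=O(\lambda(m))$.
\end{proof}

\subsection{The outer face of subarcs that end on a line}
\label{sec:outer}

Let $A$ be a set of $m$ subarcs of distinct arcs, whose right endpoints lie on a vertical line $\ell$. The {\em outer face} of $A$ is the unbounded component of the open half-plane to the left of $\ell$ after the subarcs are removed. We will cover its boundary by corridors. The first task is to find a suitable order of $A$, and this is done with representatives.

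\begin{lemma}\label{lem:order}
In $O(m\log m)$ time, we can arrange $A$ into a list with the following property. Let $q$ be a generic point of the outer face, let $a$ pass below $q$, and let $b$ pass above $q$. Then $a$ precedes $b$, and $a$ is not above $b$ at any abscissa up to $x(q)$.
\end{lemma}
\begin{proof}
We first show that $q$ can be reached from $x=-\infty$ by an $x$-monotone path that avoids $A$. Draw vertical lines through all endpoints and crossings. These lines and the subarcs cut the half-plane into cells. No subarc ends before $\ell$, so each cell has at most one neighbor on its left. The adjacency graph of the cells is therefore a forest in which the parent of a cell is its left neighbor. The outer face corresponds to the tree rooted at the leftmost cell, which gives the path.

To build the list, we sweep a vertical line from left to right. The subarcs met so far are partitioned into classes, and each class has one of its members as its {\em representative}. The representatives are kept in a balanced search tree in vertical order. The list is the concatenation of the classes in this order, from bottom to top. At a left endpoint, we insert a new singleton class. When two adjacent representatives cross, we concatenate their classes and keep just one of the two representatives. Crossings that involve other subarcs are ignored. There are at most $2m$ events, each taking $O(\log m)$ time. No event changes the relative order of elements already in the list.

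Consider the moment at which the sweep line reaches $q$. The swept portions of the members of any one class form a connected set, so they all lie on the same side of the monotone path to $q$. Hence the representative of $a$ is below $q$ and that of $b$ is above $q$, so $a$ precedes $b$. The path also separates $a$ from $b$ at all abscissae up to $x(q)$.
\end{proof}

\begin{lemma}\label{lem:outer}
In $O(\lambda_{s+1}(m)\log m)$ time, we can compute two plane sets, consisting of $O(\lambda_{s+1}(m))$ pieces of the elements of $A$, that cover the part of the boundary of the outer face off $\ell$.
\end{lemma}
\begin{proof}
Build a balanced binary tree on the list of Lemma~\ref{lem:order}, and view each node as a block. Compute both envelopes of every node. A node $w$ is active on an interval that begins at the smallest abscissa $\beta(w)$ of its elements, unless $c(w)\leq\beta(w)$, in which case it is never active.

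We compute the corridors from the root downward. The corridor of the root has no edges. Let $u$ and $u'$ be the first and second child of $w$. Then $f_u=f_w$, and $g_u$ is the minimum of $g_w$ and the lower envelope of $u'$. The formulas for $u'$ are symmetric. The children are active only where $w$ is, and to the left of $\beta(w)$ their floors and ceilings agree with those of $w$. Hence one scan of the corridor of $w$ and the envelopes of its children finds the corridors of $u$ and $u'$. By Lemma~\ref{lem:size}, each level of the tree takes $O(\lambda_{s+1}(m))$ time.

The first plane set is obtained from the floors in the corridors of the leaves, together with the upper envelope of $A$. These are restrictions of a nondecreasing sequence of functions, so no two of their edges cross. To remove overlaps, we cut the edges lying on each element at all of their endpoints and keep one copy of each piece. This takes a sort and leaves $O(\lambda_{s+1}(m))$ pieces. The second plane set is obtained in the same way from the ceilings and the lower envelope of $A$.

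Let $q$ be a generic boundary point of the outer face, and assume by symmetry that the face lies just above $q$. If no element passes above $q$, then $q$ is on the upper envelope of $A$. Otherwise, let $b$ be the first element of the list that passes above $q$. Apply Lemma~\ref{lem:order} to a point just above $q$. Among the elements that have started by $x(q)$, those preceding $b$ are exactly those passing below that point, and none of them has yet been above an element following $b$. Thus the leaf $b$ is active at $x(q)$, and $q$ lies on its floor. The nongeneric boundary points are covered too, because subarcs are closed.
\end{proof}

\subsection{The zone of a line}
\label{sec:zone}

Now let $A$ be obtained from $m$ arcs of $S$ that cross a vertical line $\ell$, by keeping their portions to the right of $\ell$. We assume that $\ell$ contains no endpoint or crossing of $S$, and that $\ell$ is the line $x=0$. Remove $A$ from the open half-plane $x>0$. The {\em zone} consists of the remaining components that have a segment of $\ell$ on their boundary.

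We will divide $A$ into groups such that, within each group, the zone is covered by two applications of Lemma~\ref{lem:outer}. The groups are defined by closing abscissae, which we compute first.

\paragraph{Computing the closing abscissae.}
List $A$ from bottom to top along $\ell$. Let $\Delta$ be the smallest power of two that is at least $\log\log m$. Let $h$ be the smallest multiple of $\Delta$ that is at least $\log m$. Place the list at the first $m$ leaves of a complete binary tree of height $h$, discard the empty nodes, and compute both envelopes of every node. Let $e(a)$ be the abscissa of the right endpoint of $a$. For a node $u$, put $e(u)=\max_{a\in u}e(a)$ and
\[
z(u)=\min\{c(u),e(u)\}.
\]
Then $u$ is active exactly on $(0,z(u))$. We want $z(u)$ for all nodes whose depth is a multiple of $\Delta$.

The top-down method of Lemma~\ref{lem:outer} would now cost $O(\lambda_{s+2}(m))$ per level, which is too much. We therefore work mostly with corridors relative to a nearby ancestor, which are smaller. For a descendant $u$ of $v$, let $C(v,u)$ be the corridor of $u$ in the sublist $v$, and let $(0,z(v,u))$ be its domain. Let $\calC(v,D)$ be the collection of the corridors $C(v,u)$ over all descendants $u$ that are $D$ levels below $v$.

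\begin{lemma}\label{lem:local}
For $D\geq 1$, the total size of $\calC(v,D)$ is $O(\lambda_{s+1}(|v|)\sqrt D)$.
\end{lemma}
\begin{proof}
Let $k\leq 2^D$ be the number of these descendants. Their upper envelopes have $M=O(\lambda_{s+1}(|v|))$ edges in total, and $M\geq k$. Cut the half-plane into $O(M/k)$ vertical slabs, each with at most $k$ right endpoints of these edges in its interior. At most $2k$ edges meet the interior of any one slab.

Clip these edges to the slab and list them block by block, with one block for each descendant that contributes an edge. If a descendant is active at a generic abscissa of the slab, then its block in the new list is also active there and has the same floor. By Lemma~\ref{lem:size}, the floors have $O(\lambda_{s+2}(2k))=O(k\log^* k)=O(k\sqrt D)$ edges in the slab. Summing over the slabs gives $O(M\sqrt D)$. The ceilings are symmetric.
\end{proof}

The next lemma composes relative corridors. The point is that the corridor of the intermediate node is scanned only a constant number of times, however many descendants that node has.

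\begin{lemma}\label{lem:compose}
Let $w$ be a descendant of $v$, and let $u_1,\ldots,u_k$ be the descendants of $w$ at some depth, in list order. Given $C(v,w)$ and all $C(w,u_j)$, we can compute all $C(v,u_j)$ in time linear in the total size of the given corridors.
\end{lemma}
\begin{proof}
Let $f$ and $g$ be the floor and ceiling of $w$ in $v$. Let $f_j$ and $g_j$ be those of $u_j$ in $w$. As unrestricted functions, they satisfy $f_1\leq\cdots\leq f_k$ and $g_1\leq\cdots\leq g_k$. The floor of $u_j$ in $v$ is $\max\{f,f_j\}$, and its ceiling is $\min\{g,g_j\}$.

We use the following procedure. Suppose that $\phi_1\leq\cdots\leq\phi_k$, and that $f$ and $\phi_j$ are available on $(0,\zeta_j)$ for each $j$. The procedure computes
\[
\theta_j=\min\bigl\{\zeta_j,\ \inf\{x>0\mid f(x)>\phi_j(x)\}\bigr\}\qquad (j=1,\ldots,k).
\]
It maintains the largest value $\xi$ found so far, initially $0$, and a pointer into $f$ at $\xi$. When it turns to $j$, monotonicity gives $f\leq\phi_j$ on $(0,\xi)$. If $\zeta_j\leq\xi$, then $\theta_j=\zeta_j$. Otherwise, it scans $f$ and $\phi_j$ from $\xi$ until it reaches $\theta_j$. The pointer into $f$ moves only to the right, so the total time is linear. Whenever $\theta_j<\zeta_j$, we also obtain the position of $\theta_j$ in $f$.

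First run the procedure with $\phi_j=g_j$ and $\zeta_j=\min\{z(v,w),z(w,u_j)\}$. A symmetric run, in decreasing order of $j$, finds where $f_j$ first exceeds $g$. For each $j$, the smaller of the two results is $z(v,u_j)$, since the comparisons of $f$ with $g$ and of $f_j$ with $g_j$ are already reflected in $\zeta_j$.

Next run the procedure with $\phi_j=f_j$ and $\zeta_j=z(v,u_j)$. On $(0,\theta_j)$, the new floor is $f_j$. On $I_j=(\theta_j,\zeta_j)$, we compute it by merging $f$ with $f_j$. The merges take linear time in total, provided that no abscissa lies in three of the intervals $I_j$.

Suppose that $x\in I_i\cap I_j\cap I_l$ with $i<j<l$. Since $\theta_l<x$, there is an $x'\in(0,x)$ with $f(x')>f_l(x')$. Some element $b$ of $u_j$ is defined at $x$. It starts on $\ell$, so it is also defined at $x'$. Hence
\[
f(x')>f_l(x')\geq b(x')\geq g_i(x').
\]
This gives $z(v,u_i)\leq x'<x$, contradicting $x\in I_i$. The ceilings are computed symmetrically.
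\end{proof}

\begin{lemma}\label{lem:closing}
The values $z(u)$, for all nodes $u$ whose depth is a multiple of $\Delta$, can be computed in $O(\lambda_{s+1}(m)\log m)$ time.
\end{lemma}
\begin{proof}
We proceed in stages $D=1,2,4,\ldots,\Delta$. Stage $D$ computes $\calC(v,D)$ for every internal node $v$ whose depth is a multiple of $D$. In stage $1$, the corridor of a child is just an envelope of its sibling, if there is one, clipped to the range of the child. By Lemma~\ref{lem:compose}, stage $2D$ takes time linear in the output of stage $D$. By Lemma~\ref{lem:local}, that output has size
\[
O\bigl((h/D)\cdot\lambda_{s+1}(m)\sqrt D\bigr)=O\bigl(h\,\lambda_{s+1}(m)/\sqrt D\bigr).
\]
These bounds decrease geometrically, so all stages together take $O(\lambda_{s+1}(m)\log m)$ time.

Let $o$ be the root. For $i=2,\ldots,h/\Delta$, we obtain $\calC(o,i\Delta)$ from $\calC(o,(i-1)\Delta)$ and the output of stage $\Delta$, again by Lemma~\ref{lem:compose}. By Lemma~\ref{lem:size}, each $\calC(o,i\Delta)$ has size $O(m\log^* m)$. Their total size is $O(m\log^* m\cdot\log m/\log\log m)=O(m\log m)$, so this step stays within the time bound. Finally, $z(u)=z(o,u)$.
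\end{proof}

\paragraph{Forming the groups.}
From now on, we keep only the nodes whose depth is a multiple of $\Delta$. They form a tree of height $O(\log m)$ in which each node has at most $2^\Delta\leq\log^2 m$ children. The root has closing abscissa $\infty$.

For each $a\in A$, we walk from the root toward the leaf of $a$. We stop at the first node $u$ with $c(u)<e(a)$, or at the leaf if there is no such node, and we put $a$ into the {\em group} $G_u$. Since $e(a)\leq e(u)$, the test is equivalent to $z(u)<e(a)$. The groups partition $A$ and have two properties.
\begin{enumerate}
\item[(G1)] If $a\in G_u$ and $u$ is not a leaf, then $c(u)=z(u)<e(a)$.
\item[(G2)] If $a\in G_u$ and $w$ is the parent of $u$, then $e(a)\leq c(w)$.
\end{enumerate}
The first property lets us cover the zone within each group. The second limits the crossings between groups.

\begin{lemma}\label{lem:group}
For a group $G_u$ of size $k$, we can compute in $O(\lambda_{s+1}(k)\log m)$ time at most four plane sets, consisting of $O(\lambda_{s+1}(k))$ pieces of its elements, that cover all boundary points of the zone lying on $G_u$.
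\end{lemma}
\begin{proof}
Apply the mirror image of Lemma~\ref{lem:outer} to $G_u$, whose left endpoints lie on $\ell$. If $u$ is not a leaf, also clip $G_u$ to the left of the line $x=c(u)$. By (G1), all clipped elements end on that line, and we apply Lemma~\ref{lem:outer} to them as well.

Let $Z$ be a component of the zone, and let $q$ be a generic point of its boundary on an element of $G_u$. Let $I$ be a segment of $\ell$ on the boundary of $Z$ that contains no endpoint of $A$. If $I$ does not lie between two elements of $u$, then it lies above all of $G_u$ or below all of $G_u$. So $Z$ is contained in the outer face of $G_u$ to the right of $\ell$. Then $q$ is on the boundary of that face and is covered by the first application.

Otherwise, $u$ is not a leaf, and $c(u)$ is finite by (G1). The list is in vertical order on $\ell$, so $c(u)$ is the abscissa of the first crossing of some element $a$ preceding $u$ with some element $b$ following $u$. The region bounded by $\ell$ and by the portions of $a$ and $b$ up to this crossing has $I$ on its boundary, and hence contains $Z$. Thus $Z$ lies to the left of the line $x=c(u)$. Moreover, $Z$ avoids $G_u$ and is connected through $I$ to the half-plane $x<0$. So $Z$ is contained in the outer face of the clipped group, and $q$ is covered by the second application.
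\end{proof}

\begin{lemma}\label{lem:types}
In $O(m\log m)$ time, we can assign one of $O(\log^3 m)$ types to each group so that elements of different groups of the same type are disjoint.
\end{lemma}
\begin{proof}
For an internal node $w$, let $H_w$ be the union of the groups of its children. Fix a depth, and consider the nodes $w$ at that depth with $H_w\neq\emptyset$, in list order. The {\em weight} of $w$ is $\max_{a\in H_w}e(a)$. The weights are distinct by general position.

Suppose that $a\in H_w$ and $b\in H_{w'}$ cross at abscissa $x$, where $w'$ is heavier than $w$. Every node $w''$ between $w$ and $w'$ has $c(w'')\leq x$. By (G2), its weight is at most $x$, and $x<e(a)$. Hence $w'$ is the nearest heavier node on its side of $w$.

We color the nodes with three colors in decreasing order of weight. Each node receives a color different from those of its nearest heavier nodes on the two sides. Then $H_w$ and $H_{w'}$ do not meet whenever $w\neq w'$ have the same depth and color. The type of $G_u$ consists of the depth of $u$, the color of its parent, and the rank of $u$ among its siblings. Different groups of the same type have different parents of the same depth and color, so they are disjoint. There are $O(\log m)\cdot 3\cdot\log^2 m$ types. The time is dominated by sorting at most $m$ weights.
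\end{proof}

For each type, we unite the corresponding plane sets of Lemma~\ref{lem:group} over all groups of that type. By Lemma~\ref{lem:types}, each union is again a plane set. The superadditivity of $\lambda_{s+1}$ now gives the following.

\begin{lemma}\label{lem:zone}
In $O(\lambda_{s+1}(m)\log m)$ time, we can compute $O(\log^3 m)$ plane sets, consisting of $O(\lambda_{s+1}(m))$ pieces of the elements of $A$, that cover the part of the boundary of the zone off $\ell$.
\end{lemma}

\subsection{The general case}
\label{sec:general}

We build an interval tree on $S$. Each node $v$ has a vertical line $\ell_v$ and stores the set $S_v$ of those arcs passed to $v$ that cross $\ell_v$. The remaining arcs go to the left or right child. At the root, $\ell_v$ passes through $p$. At any other node, $\ell_v$ lies immediately to the right of the median endpoint of the arcs passed to $v$. The tree has height $O(\log n)$ and takes $O(n\log n)$ time to build. The sets $S_v$ at any one depth below the root lie in disjoint open vertical slabs, none of which contains $p$.

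We cut the arcs of each $S_v$ at $\ell_v$. We then apply Lemma~\ref{lem:zone} to the right halves and its mirror image to the left halves. Plane sets from different nodes of the same depth can be united. This gives plane sets $E_1,\ldots,E_t$ with $t=O(\log^4 n)$ and total size $O(\lambda_{s+1}(n))$.

To see that they cover the boundary of $F_p(S)$, observe that $F_p(S_v)$ meets $\ell_v$ for every $v$. At the root, $p$ itself is on $\ell_v$. At any other node, the vertical line through $p$ avoids $S_v$, so $F_p(S_v)$ is the unbounded face. Now let $q$ be a generic boundary point of $F_p(S)$ on an arc of $S_v$, say to the right of $\ell_v$. A point of $F_p(S)$ next to $q$ can be joined to $\ell_v$ inside $F_p(S_v)$. Stopping this path at its first point on $\ell_v$ shows that $q$ is on the boundary of the zone of the right halves. Hence $q$ is covered.

Thus $F_p(S)$ is a connected open set that avoids the sets $E_i$ and whose boundary is contained in their union. It is therefore a face of their arrangement, and we have proved the following theorem.

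\begin{theorem}\label{theo:cover}
In $O(\lambda_{s+1}(n)\log n)$ time, we can compute $t=O(\log^4 n)$ plane sets $E_1,\ldots,E_t$ of total size $O(\lambda_{s+1}(n))$ such that $F_p(S)=F_p(E_1\cup\cdots\cup E_t)$.
\end{theorem}

\section{Computing the face from the plane sets}
\label{sec:merge}

Let $E_1,\ldots,E_t$ be plane sets with at most $N$ subarcs in total, where $t=\log^{O(1)}N$. Let $E$ be their union, taken with multiplicity. In this section, we compute $F_p(E)$ in $O(N\log N)$ time.

Merging the $t$ faces $F_p(E_i)$ in pairs would take $\log t$ rounds, each costing $O(\log N)$ per edge. We keep these rounds, but we first localize them to cells of polylogarithmic size, so that a round costs only $O(\log\log N)$ per edge.

Ties between abscissae are broken by ordinates. This amounts to an infinitesimal shear, after which distinct vertices have distinct abscissae. We also restrict all faces to a box that contains $E$ and $p$, and remove the box at the end.

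\subsection{The face of the representatives}

Disjoint subarcs have a consistent vertical order, so a run of consecutive subarcs can be represented by one of its members.

\begin{lemma}\label{lem:rep}
For any integer $k\geq 1$, we can find in $O(N\log N)$ time a set $R\subseteq E$ of size $O((N\log N)/k)$ such that every vertical segment disjoint from $R$ meets $O(tk\log N)$ subarcs of $E$.
\end{lemma}
\begin{proof}
Consider one set $E_i$. Say that $a$ is below $b$ if this is so at some abscissa interior to both $x$-ranges, and hence at all such abscissae. This relation is acyclic. Indeed, it has no cycle of length two, and a longer cycle can be shortened by omitting the subarc whose right endpoint is leftmost. A sweep reports the $O(|E_i|)$ pairs that are ever vertically adjacent, and a topological sort then gives a linear order that extends the relation.

Insert the subarcs in this order into a segment tree on their open $x$-ranges~\cite{BCKO}. Each subarc enters $O(\log N)$ lists, and each list is sorted vertically. We put every $k$th element of every list into $R$.

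A vertical segment meets a run of consecutive elements in each of the $O(\log N)$ lists on its search path. If it avoids $R$, every such run has fewer than $k$ elements. Apart from these, the segment can meet only subarcs with an endpoint on it. These all end at a single point, so there are $O(1)$ of them in $E_i$. Summing over $i$ proves the lemma.
\end{proof}

We set $k=t\lceil\log N\rceil^3$, so that $|R|=O(N/(t\log^2 N))$. Let $\kappa=O(t^2\log^4 N)$ be the bound of Lemma~\ref{lem:rep} on the number of subarcs met, chosen so that $\kappa\geq t$. For $I\subseteq\{1,\ldots,t\}$, define
\[
F_I=F_p\Bigl(R\cup\bigcup_{i\in I}E_i\Bigr).
\]
We write $F_0$ for $F_\emptyset$ and $F_i$ for $F_{\{i\}}$. Every $F_I$ is contained in $F_0$, and $F_{I\cup J}$ is the component of $F_I\cap F_J$ that contains $p$. Our goal is $F_{\{1,\ldots,t\}}=F_p(E)$.

By Lemma~\ref{lem:gss}, $F_0$ has $O(|R|\log N)=O(N/t)$ edges and can be computed in $O(|R|\log^3 N)=O(N\log N)$ time. For each $i$, we compute $F_p(E_i)$ by a sweep. We then merge it with $F_0$ by Lemma~\ref{lem:redblue}, with $p$ as the only marked point. This yields $F_i$ and shows that $|F_i|=O(|E_i|+N/t)$, no matter how often $E_i$ crosses $R$. Hence $\sum_i|F_i|=O(N)$, and all the faces $F_i$ are obtained in $O(N\log N)$ time.

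\subsection{Dividing the face into small cells}

From every vertex of $F_0,F_1,\ldots,F_t$, we extend a vertical segment upward and downward within $F_0$ until it reaches the boundary of $F_0$. The resulting maximal open vertical segments in $F_0$ are the {\em walls}. They divide $F_0$ into $O(N)$ trapezoids with curved tops and bottoms, each having $O(1)$ walls. A sweep constructs them in $O(N\log N)$ time.

A wall is disjoint from $R$, so it meets at most $\kappa$ subarcs of $E$. Consider an edge of some $F_i$ that meets the interior of a trapezoid $\tau$. It cannot cross the top or bottom of $\tau$. It also cannot end between the two sides of $\tau$, because its endpoints generate walls. So it runs from one side of $\tau$ to the other. By Lemma~\ref{lem:rep}, there are at most $\kappa$ such edges over all $i$. The boundary of any $F_I$ lies on the boundaries of $F_0$ and the faces $F_i$ with $i\in I$. Hence $F_I\cap\tau$ has $O(\kappa^2)$ edges.

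The graph in which two trapezoids are adjacent when they share a wall is planar. We apply Lemma~\ref{lem:separator} to it with $r=\kappa^2$ and obtain $O(N/\kappa)$ trapezoids. Their walls are called {\em doors}, and the components of $F_0$ minus the doors are called {\em cells}. There are $O(N/\kappa)$ doors, and each cell consists of at most $\kappa^2$ trapezoids.

We store a face $F_I$ in {\em divided form}, as follows. Its {\em parts} are the components of $F_I$ minus the doors, and they are grouped by cell. Its {\em openings} are the components of its intersections with the doors. The openings are sorted along each door, and each has pointers to the parts on its two sides.

\begin{lemma}\label{lem:divided}
Let $\mathcal I$ be a partition of $\{1,\ldots,t\}$. The faces $F_I$ with $I\in\mathcal I$ have $O(N)$ openings in total, and their divided forms have total size $O(N\log^* N)$. The parts of one face in one cell have $O(\kappa^4)$ edges.
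\end{lemma}
\begin{proof}
On a fixed door, the number of openings of $F_I$ is at most one more than the number of subarcs of $\bigcup_{i\in I}E_i$ that meet the door. Summing over $I$ gives at most $t+\kappa\leq 2\kappa$ openings per door, and so $O(N)$ in all. By Lemma~\ref{lem:gss} and superadditivity, the undivided faces have
\[
O(\lambda_{s+2}(t|R|+N))=O(N\log^* N)
\]
edges in total. Each opening adds $O(1)$ edges. The last statement follows from the bound of $O(\kappa^2)$ edges per trapezoid.
\end{proof}

For each $i$, one sweep over the edges of $F_i$ and the doors produces the divided form of $F_i$. The cell of a part is read from an adjacent door. If there is no such door, the part is all of $F_i$ and lies in the cell of $p$. The sweeps process $O(\sum_i|F_i|+tN/\kappa+N)=O(N)$ events altogether, so they take $O(N\log N)$ time.

\subsection{Merging inside the cells}

We now combine the faces along a balanced binary tree on $\{1,\ldots,t\}$. Given the divided forms of $F_I$ and $F_J$ for two siblings $I$ and $J$, we compute that of $F_{I\cup J}$ in three steps.

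\begin{enumerate}
\item On each door, merge the two sorted lists of openings to find the components of the intersection of $F_I\cap F_J$ with the door. Call them {\em candidates}. Mark a point immediately to the left and a point immediately to the right of each candidate. Also mark $p$.

\item In each cell that contains a marked point, apply Lemma~\ref{lem:redblue}. The red regions are the parts of $F_I$ in the cell, and the blue regions are the parts of $F_J$ in the cell.

\item Form a graph on the regions returned in the second step, in which each candidate joins the regions of its two marked points. Keep the regions and candidates that are reachable from the region containing $p$.
\end{enumerate}

Every part of $F_{I\cup J}$ is a component of the intersection of a part of $F_I$ with a part of $F_J$. Since $F_{I\cup J}$ is connected, each of its parts contains $p$ or is adjacent to a candidate. The second step therefore finds all of them. A path in $F_I\cap F_J$ can pass from one such region to another only through a candidate. So the third step keeps exactly the parts and openings of $F_{I\cup J}$.

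The number of candidates on a door is at most the number of openings of $F_I$ and $F_J$ on it. By Lemma~\ref{lem:divided}, every application of Lemma~\ref{lem:redblue} thus has size $O(\kappa^4)$, and the sizes on one level of the tree add up to $O(N\log^* N)$. The first and third steps take linear time. Hence all merges together take
\[
O(N\log^* N\cdot\log\kappa\cdot\log t)=O(N\log^* N\cdot(\log\log N)^2)=O(N\log N)
\]
time. At the root, we glue the parts along the openings and obtain $F_p(E)$. This establishes the second half of the algorithm.

\begin{theorem}\label{theo:merge}
Given $t=\log^{O(1)}N$ plane sets with at most $N$ subarcs in total, the face of their overlay that contains a given point can be computed deterministically in $O(N\log N)$ time.
\end{theorem}

We apply Theorem~\ref{theo:merge} to the output of Theorem~\ref{theo:cover}, with $N=\Theta(\lambda_{s+1}(n))$. Since $\log N=\Theta(\log n)$, our main result follows.

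\begin{theorem}\label{theo:main}
Let $S$ be a set of $n$ $x$-monotone arcs in general position, any two of which intersect at most $s$ times, where $s\geq 1$ is a constant. The face of the arrangement of $S$ that contains a given point can be computed deterministically in $O(\lambda_{s+1}(n)\log n)$ time.
\end{theorem}

\begin{corollary}\label{cor:segments}
A single face in an arrangement of $n$ segments, or of $n$ $x$-monotone arcs any two of which intersect at most once, can be computed deterministically in $O(n\log n)$ time. This is optimal in the algebraic decision tree model.
\end{corollary}

\paragraph{Remark.}
The same bound holds for the zone of an additional arc $\gamma$ that crosses each arc of $S$ a constant number of times. As observed in~\cite{EGPPSS}, opening an infinitesimal gap at each crossing with $\gamma$ turns the zone into a single face of an arrangement of $O(n)$ arcs. We claim optimality only for $s=1$. For $s\geq 2$, the only lower bound we know is $\Omega(n\log n)$, and any improvement of Theorem~\ref{theo:main} would also improve Hershberger's bound for lower envelopes.

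\end{document}
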